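\documentclass[reqno,centertags,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Transition fronts for monostable reactions]{A characterization of multidimensional transition fronts for monostable reactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

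\begin{abstract}
We determine which entire solutions of a homogeneous monostable reaction-diffusion equation with $f'(0)>0>f'(1)$ are transition fronts. The result covers every dimension, every entire solution $0<u<1$, and both pulled and pushed reactions. It requires neither concavity nor the Fisher-KPP condition. Each such solution increases in time, and its large-scale shape is described by a compact convex set $\cK$ that also contains every value of $-\nabla u/u_t$. The solution is a transition front exactly when $0\notin\cK$, or equivalently, when it fails to converge to $1$ along some straight line in space-time. Its level sets are then Lipschitz graphs. We also characterize the solutions with bounded width. For Fisher-KPP reactions, this proves a conjecture of Alwan, Han, Lin, Tao, and Zlato\v{s} and settles all the cases left open by their theorem.
\end{abstract}

\maketitle

\section{Introduction}

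This paper is about entire solutions of
\begin{equation}\label{eq}
u_t=\Delta u+f(u)\qquad\text{on }\RR\times\RR^d,
\end{equation}
where $d\ge1$ and the reaction $f\in C^{1+\gamma}([0,1])$, with $\gamma\in(0,1)$, is \emph{monostable}:
\begin{equation}\label{hyp}
f(0)=f(1)=0,\qquad f>0\text{ on }(0,1),\qquad f'(0)=1,\qquad f'(1)<0.
\end{equation}
Any positive value of $f'(0)$ can be scaled to $1$. We do not impose the Fisher-KPP condition $f(u)\le u$ from \cite{Fisher,KPP}. The set of all entire solutions with $0<u<1$ will be denoted $\cE$.

The following facts are classical \cite{AW,Uch}. There is $c^*\ge2$ such that the problem
\begin{equation}\label{front}
U''+cU'+f(U)=0,\qquad 0<U<1,\qquad U(-\infty)=1,\qquad U(\infty)=0
\end{equation}
is solvable if and only if $c\ge c^*$. Its solution is unique up to a shift and has $U'<0$. If $c>c^*$, then $-U'/U$ converges at $\infty$ to the smaller root of $\lambda^2-c\lambda+1$. Moreover, every solution $0\le u\le1$ of the Cauchy problem with a non-zero continuous initial datum satisfies
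\begin{equation}\label{AW}
\lim_{t\to\infty}\inf_{|x|\le ct}u(t,x)=1\qquad\text{for each }c<c^*.
\end{equation}
Fisher-KPP reactions have $c^*=2$. When $c^*>2$, the slowest front is \emph{pushed}, and its speed is not determined by the linearization at $0$.

It is convenient to label a planar front by its \emph{slowness}, that is, its direction divided by its speed. For $|p|\le1/c^*$, let $\Psi_p$ be the increasing function with limits $0$ and $1$ and with $\Psi_p(0)=\frac12$ for which $\Psi_p(t-p\cdot x)$ solves \eqref{eq}. In particular, $\Psi_0(t)$ is the spatially constant solution.

By \eqref{AW}, each $u\in\cE$ passes from $0$ to $1$ at every point. We ask when this passage takes place in a layer of bounded thickness. The notions that express this are the transition fronts of Berestycki and Hamel \cite{BH1,BH2} and the solutions with bounded width of Zlato\v s \cite{Zbw}. We state them in the form used in \cite{AHLTZ,Zbw}. Write
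\[
\Omega_\ep(t):=\{x:u(t,x)\ge\ep\},\qquad \Omega'_\ep(t):=\{x:u(t,x)\le\ep\},
\]
and let $B_L(E)$ be the open $L$-neighborhood of $E\subseteq\RR^d$, with $B_L:=B_L(0)$.

\begin{defn}\label{def}
Let $u\in\cE$.
\begin{enumerate}[(i)]
\item $u$ has \emph{bounded width} if for every $\ep\in(0,\frac12)$ there is $L$ such that $\Omega_\ep(t)\subseteq B_L(\Omega_{1-\ep}(t))$ for all $t\in\RR$.
\item $u$ has \emph{doubly bounded width} if, in addition, for every $\ep\in(0,\frac12)$ there is $L$ such that $\Omega'_{1-\ep}(t)\subseteq B_L(\Omega'_\ep(t))$ for all $t\in\RR$.
\item $u$ is a \emph{transition front} if it has doubly bounded width and there are $n,L$ such that each set $\partial\Omega_{1/2}(t)$ lies within distance $L$ of a union of at most $n$ rotated graphs of continuous functions $\RR^{d-1}\to\RR$.
\end{enumerate}
\end{defn}

Earlier work on this question concerns Fisher-KPP reactions and relies on an explicit family of solutions. That family was found by Hamel and Nadirashvili \cite{HN} for concave $f$, and by Zlato\v s \cite{Zkpp} in general. For $d=1$ and concave $f$, Hamel and Rossi \cite{HR} identified the transition fronts in it. The closest predecessor of the present paper is the multidimensional result of Alwan, Han, Lin, Tao, and Zlato\v s \cite{AHLTZ}. Let $\mathcal W_{\alpha,e}:=\{\xi:\xi\cdot e\ge\alpha|\xi|\}$ for $|e|=1$ and $\alpha\in[0,1]$.

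\begin{thm}[\cite{Zkpp} for (i), \cite{AHLTZ} for (ii)--(iv)]\label{T:old}
Let $f\in C^{1+\gamma}([0,1])$ satisfy $f(0)=f(1)=0$, $f'(0)=1$, and $0<f(u)\le u$ on $(0,1)$. For a finite positive Borel measure $\mu\ne0$ with $\supp\mu\subseteq B_1$, put
\[
v_\mu(t,x):=\int e^{-\xi\cdot x+(1+|\xi|^2)t}\,d\mu(\xi).
\]
\begin{enumerate}[(i)]
\item There are $u_\mu\in\cE$ and an increasing $h:[0,\infty)\to[0,1)$ with $h(0)=0$, $h'(0)=1$, $h(\infty)=1$ such that $h(v_\mu)\le u_\mu\le\min\{v_\mu,1\}$. If $0\notin\supp\mu$, then $u_\mu$ has bounded width.
\item If $0\notin\supp\mu\subseteq\mathcal W_{\alpha,e}$ for some $e$ and $\alpha>0$, then $u_\mu$ is a transition front.
\item If $0\in\supp\mu\subseteq\mathcal W_{\alpha,e}$ for some $e$ and $\alpha>0$, then $u_\mu$ does not have bounded width.
\item If $\supp\mu$ lies in no half-space $\mathcal W_{0,e}$, then $u_\mu$ has bounded width but is not a transition front.
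\end{enumerate}
\end{thm}

This leaves out the measures supported in a half-space but in no narrower cone. For these, it was conjectured in \cite{AHLTZ} that $u_\mu$ is not a transition front when $0\notin\supp\mu$, and both questions were left open when $0\in\supp\mu$. The theorem also says nothing about entire solutions other than the $u_\mu$, such as those that involve the critical speed, or about other monostable reactions. Guo, Wang, and Zhou \cite{GWZ} recently proved the conjecture from \cite{HN} that for concave $f\in C^2$, every entire solution is a limit of finite mixtures of planar solutions. Their main results do not address Definition \ref{def}, and their method uses concavity.

Our main result treats all of $\cE$ for all reactions \eqref{hyp}, without any representation formula. We will see that each $u\in\cE$ has $u_t>0$. We can therefore define its \emph{arrival time} $\tau$ by $u(\tau(x),x)=\frac12$, and its \emph{slowness set} by
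\[
\cK_u:=\overline{\ch}\left\{-\frac{\nabla u(t,x)}{u_t(t,x)}:(t,x)\in\RR\times\RR^d\right\},
\]
where $\ch$ is the convex hull. A \emph{limit of translates} of $u$ is a locally uniform limit of functions $u(t_n+\cdot,x_n+\cdot)$.

\begin{thm}\label{T:main}
Let $f$ satisfy \eqref{hyp} and let $u\in\cE$. Then $u_t>0$ and the following hold.
\begin{enumerate}[(i)]
\item We have $\cK_u\subseteq\bar B_{1/c^*}$ and, locally uniformly in $x$,
\begin{equation}\label{blow}
\lim_{r\to\infty}\frac{\tau(rx)}r=\min_{p\in\cK_u}p\cdot x.
\end{equation}
If $p$ is an extreme point of $\cK_u$, then $\Psi_p(t-p\cdot x)$ is a limit of translates of $u$.
\item The following statements are equivalent:
\begin{enumerate}[(a)]
\item $u$ is a transition front;
\item $u$ has doubly bounded width;
\item $0\notin\cK_u$;
\item $u_t+w\cdot\nabla u\le0$ on $\RR\times\RR^d$ for some $w\in\RR^d$;
\item $u(t,tw)\not\to1$ as $t\to\infty$ for some $w\in\RR^d$.
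\end{enumerate}
When they hold, all level sets of all $u(t,\cdot)$ are Lipschitz graphs in one common direction. Also, $|t|^{-1}\dist(0,\partial\Omega_{1/2}(t))\to c_\pm$ as $t\to\pm\infty$, where
\begin{equation}\label{speeds}
c^*\le c_-:=\frac1{\max_{p\in\cK_u}|p|}\le c_+:=\frac1{\min_{p\in\cK_u}|p|}<\infty .
\end{equation}
\item $u$ has bounded width if and only if $\Psi_0(t)$ is not a limit of translates of $u$. It does not have bounded width if $0$ is an extreme point of $\cK_u$. It has bounded width in each of the following cases:
\begin{enumerate}[(a)]
\item $0\notin\cK_u$;
\item $\cK_u\ne\{0\}$ and $0$ lies in the relative interior of $\cK_u$;
\item $t^{-1}\ln u(t,0)\not\to1$ as $t\to-\infty$.
\end{enumerate}
\end{enumerate}
\end{thm}

\textit{Remarks.} 1. In \eqref{blow}, the inequality $\ge$ is obvious. The opposite inequality says that a slowness observed at a single point, at any level of $u$, always constrains the shape of $u$ at the largest scale. Hence $u$ inherits every directional monotonicity and every translation invariance of the limit in \eqref{blow}.
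\smallskip

2. By (ii), an entire solution is a transition front as soon as one observer moving with constant velocity is not engulfed by it. The condition on graphs in Definition \ref{def}(iii) is redundant, and a single graph always suffices.
\smallskip

3. A convex subset of a sphere is a point, so $c_-=c_+$ only for planar traveling fronts. Thus every other transition front accelerates. For $d=1$ and concave $f$, results of this kind go back to \cite{HR}.
\smallskip

4. If $u(t,x)=V(x-tw)\in\cE$, then $p\cdot w=1$ on $\cK_u$. So every traveling wave is a transition front, with no condition imposed at infinity. Its speed $|w|$ is at least $c^*$, and it is planar if $|w|=c^*$.
\smallskip

5. We do not parametrize $\cE$. For reactions that are not Fisher-KPP, we also do not determine which convex sets occur as $\cK_u$.
\smallskip

The explicit conditions in (iii) leave out only some solutions for which $0$ is a non-extreme point of the relative boundary of $\cK_u$. Our second result completes Theorem \ref{T:old}, and it shows that in this case $\cK_u$ cannot decide whether the width is bounded.

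\begin{thm}\label{T:kpp}
Let $f,\mu,v_\mu,u_\mu$ be as in Theorem \ref{T:old}, and let $K:=\ch(\supp\mu)$.
\begin{enumerate}[(i)]
\item $u_\mu$ is a transition front if and only if $0\notin K$, that is, if and only if the hypothesis of Theorem \ref{T:old}(ii) holds.
\item $u_\mu$ has bounded width if and only if
\begin{equation}\label{crit}
\inf\{\Delta v_\mu(t,x):v_\mu(t,x)=1\}>0.
\end{equation}
This holds if $0\notin\supp\mu$, and also if $K\ne\{0\}$ has $0$ in its relative interior. It fails if $0$ is an extreme point of $K$.
\item In the remaining case, $\supp\mu$ does not determine the answer. For $d=2$ and $b\ge0$, let $\mu_b$ have density $1$ on the segment $\{0\}\times[0,\frac12]$ and density $\xi_2^{\,b}$ on the segments $\{\pm\frac12\}\times[0,\frac12]$, with respect to arc length. Then $u_{\mu_b}$ has bounded width if and only if $b\le\frac14$.
\end{enumerate}
\end{thm}

The heart of the paper is \eqref{blow}. To prove it, we follow $u$ backward in time along a diffusion for which $-\nabla u/u_t$ is a bounded martingale. Since this martingale converges, $u$ is asymptotically planar around a typical path. The path divides its time between the core of a pushed front and the region where $u$ is exponentially small. We compute its velocity in both regimes, and then use far away points of the path as sources that bound $u$ from below.

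The use of a diffusion for which quotients of derivatives of a solution are harmonic comes from work on De Giorgi's conjecture \cite{BBG}, and it is related to the adjoint method of Evans \cite{Evans}. Integrability of an exponential weight is used in \cite{GGHR} to separate pushed from pulled fronts, and it plays the same role here. For bistable and ignition reactions, blow-down limits of arrival times were studied by Wang \cite{Wang}. Our a priori bounds adapt arguments of Hamilton \cite{Ham} and the sliding method \cite{BN}. For concave $f$, such bounds and the inequality $u_t>0$ appear in \cite{GWZ}.

Sections \ref{s:i}--\ref{s:iii} prove the three parts of Theorem \ref{T:main}, and Section \ref{s:kpp} proves Theorem \ref{T:kpp}. The a priori bounds are established in the Appendix.

\section{Proof of Theorem \ref{T:main}(i)}\label{s:i}

We write $\kappa:=-f'(1)>0$. Unless stated otherwise, constants $C$ depend only on $f$ and $d$. Since $f'(u)$ is H\"older continuous, $u_t$ and the components of $\nabla u$ are classical solutions of the linearized equation $z_t=\Delta z+f'(u)z$.

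\subsection{A priori estimates}
The following lemma is proved in the Appendix.

\begin{lem}\label{L:apriori}
The following hold uniformly in $u\in\cE$.
\begin{enumerate}[(i)]
\item $|\nabla u|\le u_t$, \ $C^{-1}u(1-u)\le u_t\le Cu(1-u)$, \ and \ $|\nabla u_t|\le Cu_t$.
\item For each $\ep\in(0,1)$ there is $\delta_\ep\in(0,\frac12)$ such that
\begin{equation}\label{LY}
\frac{u_t}u\ge1-\ep+\frac{|\nabla u|^2}{u^2}\qquad\text{wherever }u\le\delta_\ep .
\end{equation}
Consequently, if $\sigma\ge0$ and $|w|^2\le4(1-\ep)$, then
\begin{equation}\label{harnack}
\ln u(t+\sigma,x+\sigma w)\ge\min\left\{\ln\delta_\ep,\ \ln u(t,x)+\left(1-\ep-\tfrac14|w|^2\right)\sigma\right\}.
\end{equation}
\item For each $\delta\in(0,\frac12]$ and $c\in(0,c^*)$ there is $T$ such that $u(t,x)\ge\delta$ implies $u(t+\sigma,y)\ge1-\delta$ whenever $\sigma\ge T$ and $|y-x|\le c\sigma$.
\item Each sequence $u_n\in\cE$ has a subsequence along which one of the following holds:
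\begin{itemize}
\item $u_n\to\tilde u\in\cE$;
\item $u_n(0,0)\to0$ and $u_n/u_n(0,0)\to\tilde u>0$, where $\tilde u_t=\Delta\tilde u+\tilde u$;
\item $u_n(0,0)\to1$ and $(1-u_n)/(1-u_n(0,0))\to\tilde u>0$, where $\tilde u_t=\Delta\tilde u-\kappa\tilde u$.
\end{itemize}
The convergence is locally uniform, together with all derivatives of order at most two. We call $\tilde u$ a \emph{normalized limit}.
\end{enumerate}
\end{lem}

Fix $u\in\cE$ and let
\[
\zeta:=\ln\frac u{1-u},\qquad m:=-\frac{\nabla u}{u_t},\qquad \beta:=\frac{\nabla u_t}{u_t},\qquad F(u):=\frac{f(u)}{u(1-u)}.
\]
Then $F$ is continuous and positive on $[0,1]$, with $F(0)=1$ and $F(1)=\kappa$. By Lemma \ref{L:apriori}(i), the functions $m,\beta,\nabla\zeta$ are bounded and $C^{-1}\le\zeta_t\le C$. Hence $\tau$ is well defined, $\nabla\tau(x)=m(\tau(x),x)$ is bounded, and
\begin{equation}\label{zetatau}
C^{-1}\le\frac{\zeta(t,x)}{t-\tau(x)}\le C\qquad\text{for }t\neq\tau(x).
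\end{equation}
Lemma \ref{L:apriori}(iii) gives for each $c\in(0,c^*)$ a constant $C_c$ such that
\begin{equation}\label{spread}
\tau(y)\le\tau(x)+\frac{|x-y|}c+C_c\qquad\text{for all }x,y.
\end{equation}

\subsection{A backward diffusion}
Let $\cG:=-\partial_t+\Delta+2\beta\cdot\nabla$. Direct computation gives
\begin{equation}\label{gen}
\begin{gathered}
\cG m=0,\qquad \cG x=2\beta,\qquad \cG\ln u_t=|\beta|^2-f'(u),\\
\cG\zeta=2\beta\cdot\nabla\zeta-(1-2u)|\nabla\zeta|^2-F(u).
\end{gathered}
\end{equation}
Given a point $P_0=(t_0,X_0)$, let $P_s=(t_0-s,X_s)$ be the process with generator $\cG$, so that
\[
dX_s=2\beta(P_s)\,ds+\sqrt2\,dW_s
\]
with $W$ a standard Brownian motion. The drift is bounded and locally Lipschitz in $x$, so the process is well defined. By \cite{Aronson}, for any $\sigma,L>0$ the density of $X_\sigma$ is bounded below on $B_L(X_0)$ by a positive constant independent of $P_0$.

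We call a function $\phi$ \emph{admissible} if it is a linear function of $(t,x)$, or $\ln u_t$, or $\Xi(\zeta)$ for some $\Xi\in C^2(\RR)$ such that $\Xi'$ has finite limits and $\Xi''$ vanishes at $\pm\infty$. Note that $\ln u$ and $\ln(1-u)$ are of the last type.

\begin{lem}\label{L:path}
The following hold almost surely.
\begin{enumerate}[(i)]
\item $m(P_s)$ converges as $s\to\infty$ to a random vector $p$, whose expectation is $m(P_0)$.
\item Each normalized limit $\tilde u$ of $u(P_{s_n}+\cdot)$ with $s_n\to\infty$ satisfies $\nabla\tilde u=-p\,\tilde u_t$ for $t\le0$.
\item For all admissible $\phi$ simultaneously,
\begin{equation}\label{LLN}
\phi(P_s)=\int_0^s\cG\phi(P_\sigma)\,d\sigma+o(s)\qquad\text{as }s\to\infty.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{gen} and It\^o's formula, $m(P_s)$ is a bounded martingale.

(ii) Let $H(P):=\EE_P|p|^2$, where $\EE_P$ refers to the process started at $P$. This is a bounded solution of $\cG H=0$ and is therefore continuous. So $H(P_s)$ is a continuous bounded martingale, and it converges to $|p|^2$. Hence $N:=H-|m|^2$ satisfies $N(P_s)\to0$ almost surely. For every $P=(t,x)$ and $\sigma>0$, the martingale property gives $\EE_P|m(P_\sigma)-m(P)|^2\le N(P)$. The lower bound on the density then yields
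\[
\int_{B_L}|m(t-\sigma,x+y)-m(P)|^2\,dy\le C_{\sigma,L}N(P).
\]
Taking $P=P_{s_n}$ and passing to the limit proves (ii).

(iii) An admissible $\phi$ has bounded spatial gradient, so the martingale term in It\^o's formula is almost surely $o(s)$. This proves \eqref{LLN} for each fixed $\phi$. The functions $\Xi$ form a separable space with the norm $\|\Xi\|:=|\Xi(0)|+\|\Xi'\|_\infty+\|\Xi''\|_\infty$. We have $|\cG\,\Xi(\zeta)|\le C\|\Xi\|$ and $|\Xi(\zeta)|\le\|\Xi\|(1+|\zeta|)$, and $\zeta(P_s)=O(s)$ almost surely. So \eqref{LLN} extends from a countable dense set to all $\Xi$.
\end{proof}

\subsection{The velocity of a typical path}
In the next two lemmas we take $P_0=(0,0)$ and fix one path with the properties in Lemma \ref{L:path}. All arguments are thus deterministic. When $p\ne0$, we write $c:=1/|p|$ and $e:=cp$. When $p=0$, we let $ce:=0$.

\begin{lem}\label{L:velocity}
We have $|p|\le\frac12$, so $p=\xi/(1+|\xi|^2)$ for a unique $\xi\in\bar B_1$. Every sequence of values $s\to\infty$ has a subsequence along which
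\begin{equation}\label{velocity}
\frac{X_s}s\to-\theta ce-2(1-\theta)\xi\qquad\text{and}\qquad\frac{\ln u(P_s)}s\to-(1-\theta)(1-|\xi|^2)
\end{equation}
for some $\theta\in[0,1]$. Moreover, $\theta=0$ unless $|p|=1/c^*$.
\end{lem}

\begin{proof}
Suppose first that $p=0$. By Lemma \ref{L:path}(ii), both $\beta$ and $\nabla\zeta$ tend to $0$ along the path. Then \eqref{LLN} gives $X_s=o(s)$. The function $\phi:=\int_{1/2}^udy/f(y)$ is admissible, with $\Xi'(\zeta)=1/F(u)$, and $\cG\phi(P_s)\to-1$ by \eqref{gen}. So $\phi(P_s)=-s+o(s)$. Since $\phi/\ln u\to1$ as $u\to0$, we obtain \eqref{velocity} with $\theta=0$.

Now let $p\ne0$. For $t\le0$, every normalized limit along the path is a strictly monotone function of $z:=e\cdot x-ct$. Hence, with $a:=-e\cdot\nabla\zeta$ and $b:=-e\cdot\beta$, we have
\[
\nabla\zeta=-ae+o(1)\qquad\text{and}\qquad\beta=-be+o(1)
\]
along the path. In particular, the component of $X_s$ orthogonal to $e$ is $o(s)$. By \eqref{gen}, for each admissible $\phi$ there is a continuous function $g_\phi$ on $[0,1]\times\RR^2$ such that $\cG\phi=g_\phi(u,a,b)+o(1)$ along the path.

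Consider the distribution of $(u,a,b)(P_\sigma)$ when $\sigma$ is uniform on $[0,s]$. Pass to a subsequence along which it converges weakly to a probability measure $\nu$. Then \eqref{LLN} becomes
\begin{equation}\label{avg}
\frac{\phi(P_s)}s\to\int g_\phi\,d\nu .
\end{equation}
Each point of $\supp\nu$ is a limit point of $(u,a,b)(P_\sigma)$ as $\sigma\to\infty$, so it comes from a normalized limit. We now identify $\nu$ in three steps.

\smallskip
\emph{Step 1: the part of $\nu$ in $\{0<u<1\}$.} Let $\theta$ be the mass of this part, and suppose that $\theta>0$. The corresponding limits are solutions $U$ of \eqref{front}, which are unique up to a shift. So $c\ge c^*$, and this part of $\nu$ can be viewed as a measure $\nu_0$ in the variable $z=U^{-1}(u)\in\RR$. Put $\pi(z):=e^{cz}U'(z)^2$. Suppose that an admissible $\phi$ reduces to a function $\phi_0(z)$ when it is computed for the solution $U(e\cdot x-ct)$. Then on $\supp\nu_0$,
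\begin{equation}\label{div}
g_\phi=\phi_0''+\Big(c+\frac{2U''}{U'}\Big)\phi_0'=\frac{(\pi\phi_0')'}\pi .
\end{equation}
Any $\chi\in C^1_c(\RR)$ equals $\phi_0'$ for some bounded $\phi=\Xi(\zeta)$ such that $g_\phi$ vanishes at $u=0$ and at $u=1$. So \eqref{avg} gives $\int\pi^{-1}(\pi\chi)'\,d\nu_0=0$ for all such $\chi$. Therefore $\nu_0$ is a multiple of $\pi(z)\,dz$, and $\pi$ is integrable.

If $c>c^*$, then $-U'/U$ tends at $\infty$ to a limit smaller than $c/2$, and $\pi$ grows exponentially. Hence $c=c^*$. Since $\pi$ is integrable and $\pi'/\pi$ is bounded, $\pi(\pm\infty)=0$. For
\[
\phi\in\{e\cdot x-ct,\ \ln u_t,\ \ln u,\ \ln(1-u)\},
\]
the function $\phi_0'$ is bounded, so \eqref{div} shows that
\begin{equation}\label{core}
\int_{\{0<u<1\}}g_\phi\,d\nu=0 .
\end{equation}
Of course, \eqref{core} also holds when $\theta=0$.

\smallskip
\emph{Step 2: the parts of $\nu$ in $\{u=0\}$ and $\{u=1\}$.} On these two sets, \eqref{gen} gives the following values of $g_\phi$:
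\[
\begin{array}{c|ccc}
\phi&\ln u_t&\ln u&\ln(1-u)\\ \hline
u=0&b^2-1&2ab-a^2-1&0\\
u=1&b^2+\kappa&0&\kappa-a^2-2ab
\end{array}
\]
The function $\ln u_t-\ln u-\ln(1-u)$ is bounded by Lemma \ref{L:apriori}(i). So \eqref{avg} and \eqref{core} imply that
\[
\int_{\{u=0\}}(b-a)^2\,d\nu+\int_{\{u=1\}}(b+a)^2\,d\nu=0.
\]
Thus $b=-a$ almost everywhere on $\{u=1\}$. Next, $\ln(1-u)\le0$ yields $\int_{\{u=1\}}(\kappa+a^2)\,d\nu\le0$. Hence $\nu(\{u=1\})=0$ and $\nu(\{u=0\})=1-\theta$.

A point of $\supp\nu$ with $u=0$ comes from a solution of $V''+cV'+V=0$, with $a=-V'/V$ and $b=-V''/V'$. So $ab=ca-1$ there. Since $a=b$, we obtain
\begin{equation}\label{root}
b^2-cb+1=0\qquad\text{$\nu$-almost everywhere on }\{u=0\}.
\end{equation}
If $\theta<1$, this forces $c\ge2$. If $\theta=1$, then $c=c^*\ge2$. So $|p|\le\frac12$, and $|\xi|$ is the smaller root in \eqref{root}.

If $\theta=1$, then \eqref{velocity} follows from \eqref{avg} and \eqref{core}. Otherwise, let $b_1$ and $b_2$ be the $\nu$-averages of $b$ and $b^2$ over $\{u=0\}$. Since $g_{e\cdot x-ct}=c-2b$, we get
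\begin{equation}\label{pre}
\frac{X_s}s\to-\big(\theta c+2(1-\theta)b_1\big)e\qquad\text{and}\qquad\frac{\ln u(P_s)}s\to-(1-\theta)(1-b_2).
\end{equation}
In particular, $b_2\le1$.

\smallskip
\emph{Step 3: only the smaller root occurs.} Suppose that $b_1^2<b_2$. Then $0<b_1<1$, and there are $\theta'\in(0,1-\theta)$ and $\ep>0$ such that
\[
(1-\ep-b_1^2)\theta'>(1-\theta)(1-b_2).
\]
By \eqref{harnack} and \eqref{pre}, we have $u\ge\delta_\ep$ at the point $P_s+\theta's(1,2b_1e)$ for large $s$. The time coordinate of this point is $-(1-\theta')s$, and its spatial coordinate has norm
\[
\big(\theta c+2b_1(1-\theta-\theta')\big)s+o(s).
\]
Since $\theta c=\theta c^*$ and $2b_1<2\le c^*$, the coefficient of $s$ here is smaller than $c^*(1-\theta')$. Letting $s\to\infty$, we conclude from Lemma \ref{L:apriori}(iii) that $u(0,0)\ge1-\delta$ for all $\delta\in(0,\delta_\ep]$. This is a contradiction.

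Therefore $b$ is almost everywhere constant on $\{u=0\}$. Its value is a root of \eqref{root} that does not exceed $1$, so it equals $|\xi|$. Now \eqref{pre} is \eqref{velocity}.
\end{proof}

\subsection{From the path to the arrival time}
Let
\[
\cS:=\Big\{q\in\RR^d:\limsup_{r\to\infty}\frac{\tau(rx)}r\le q\cdot x\ \text{ for all }x\in\RR^d\Big\}.
\]
This set is closed and convex. Since $\tau$ is Lipschitz, $\cS$ does not change when $u$ is translated.

\begin{lem}\label{L:S}
We have $p\in\cS$.
\end{lem}

\begin{proof}
Otherwise there are $x,t,t'$ and a sequence of values $r\to\infty$ along which
\[
\frac{\tau(rx)}r\to t'>t>p\cdot x.
\]
Let $M$ be large, put $s:=Mr$, and pass to a subsequence as in Lemma \ref{L:velocity}. In this proof, $C$ may depend on $t,x,p$ but not on $M$ or $r$. There are two cases.

Suppose first that $|\xi|=1$ or $\theta\ge M^{-2/3}$. Then $p\neq0$ and $c\le c^*$. If $|\xi|=1$, then $c=2$ and the limits in \eqref{velocity} do not depend on $\theta$, so we may take $\theta=1$. Consider the point
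\[
Q:=P_s+(1-\theta)s(1,2\xi)=(-\theta s,\,-\theta sce+o(s)).
\]
We have $\ln u(Q)\ge-o(s)$. This is \eqref{velocity} if $\theta=1$. If $\theta<1$, it follows from \eqref{velocity} and \eqref{harnack} with arbitrarily small $\ep$. So \eqref{zetatau} gives $\tau(-\theta sce)\le-\theta s+o(s)$, and then \eqref{spread} gives
\[
t'\le-\theta M+\frac{|x+\theta Mce|}c\le p\cdot x+\frac{|x|^2}{2c^2\theta M}\le p\cdot x+CM^{-1/3}.
\]
This is false when $M$ is large.

Suppose next that $|\xi|<1$ and $\theta<M^{-2/3}$. Define the linear function
\[
\ell(\sigma,y):=(1+|\xi|^2)\sigma-\xi\cdot y=(1+|\xi|^2)(\sigma-p\cdot y).
\]
Then $\ell(t,x)>0$, and \eqref{velocity} shows that $\ln u(P_s)=\ell(P_s)+o(s)$. The segment from $P_s$ to $(rt,rx)$ has duration $\sigma=(M+t)r$. By \eqref{velocity}, its velocity $w$ satisfies $|w-2\xi|\le CM^{-2/3}$ for large $r$. So for large $M$ and small $\ep$ we have $|w|^2\le4(1-\ep)$. Using the identity $1-\frac14|w|^2=\ell(1,w)-\frac14|w-2\xi|^2$, we find that
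\[
\ln u(P_s)+\big(1-\ep-\tfrac14|w|^2\big)\sigma\ge r\big(\ell(t,x)-CM^{-1/3}-\ep(M+t)\big)-o(r).
\]
The right-hand side tends to $\infty$ if $M$ is large and then $\ep$ is small. Hence \eqref{harnack} gives $u(rt,rx)\ge\delta_\ep$ for large $r$. By \eqref{zetatau}, this implies $t'\le t$, which is again a contradiction.
\end{proof}

We can now prove Theorem \ref{T:main}(i). By Lemmas \ref{L:path}(i) and \ref{L:S}, the vector $m(0,0)=\EE p$ belongs to $\cS$. Applying this to all translates of $u$ gives $\cK_u\subseteq\cS$. On the other hand, $\nabla\tau\in\cK_u$ implies
\[
\tau(rx)-\tau(0)\ge r\min_{p\in\cK_u}p\cdot x.
\]
This proves \eqref{blow}, and the convergence is locally uniform because $\tau$ is Lipschitz. By \eqref{spread}, the limit in \eqref{blow} is at least $-|x|/c^*$. Hence $\cK_u\subseteq\bar B_{1/c^*}$.

From \eqref{blow} we also have $\min_{p\in\cK_u}p\cdot x\ge\inf_y\nabla\tau(y)\cdot x$ for all $x$. So $\cK_u$ is the convex hull of the closure of $\nabla\tau(\RR^d)$. If $p$ is an extreme point of $\cK_u$, there are therefore $x_n$ with $\nabla\tau(x_n)\to p$. A subsequence of $u(\tau(x_n)+\cdot,x_n+\cdot)$ converges to some $\tilde u\in\cE$. The function $\tilde m:=-\nabla\tilde u/\tilde u_t$ takes values in $\cK_u$, and $\tilde m(0,0)=p$. By the martingale property for $\tilde u$, for each $\sigma>0$ the vector $p$ is an average of $\tilde m(-\sigma,\cdot)$ with respect to a positive density. Since $p$ is extreme, $\tilde m\equiv p$ for $t\le0$. Hence $\tilde u=\Psi_p(t-p\cdot x)$ for $t\le0$, and then for all $t$ by uniqueness for the Cauchy problem.

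\section{Proof of Theorem \ref{T:main}(ii)}\label{s:ii}

We first express Definition \ref{def} in terms of $\tau$. By \eqref{zetatau}, for each $\ep\in(0,\frac12)$ there is $T$ such that for all $t$,
\[
\{\tau\le t-T\}\subseteq\Omega_{1-\ep}(t)\subseteq\Omega_\ep(t)\subseteq\{\tau\le t+T\}.
\]
Also, $\Omega_{1-\ep}(t)\subseteq\{\tau\le t-1\}$ when $\ep$ is small. It follows that $u$ has bounded width if and only if there is $L$ such that
\begin{equation}\label{down}
\min_{\bar B_L(x)}\tau\le\tau(x)-1\qquad\text{for all }x.
\end{equation}
Indeed, necessity follows by taking $t=\tau(x)$, and sufficiency by iterating \eqref{down}. In the same way, the additional condition in Definition \ref{def}(ii) holds if and only if there is $L$ such that
\begin{equation}\label{up}
\max_{\bar B_L(x)}\tau\ge\tau(x)+1\qquad\text{for all }x.
\end{equation}

The implications (a)$\Rightarrow$(b) and (d)$\Rightarrow$(e) are obvious.

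Assume (b). Iterating \eqref{up} gives points $x_n$ with $|x_n|\le nL$ and $\tau(x_n)\ge\tau(0)+n$. If $w$ is a limit point of $x_n/n$, then \eqref{blow} shows that
\begin{equation}\label{sep}
\min_{p\in\cK_u}p\cdot w\ge1 .
\end{equation}
So (c) holds. If instead we assume (e), then by \eqref{zetatau} there are $t_n\to\infty$ such that $t_n-\tau(t_nw)$ is bounded above. Again \eqref{blow} gives \eqref{sep}, and hence (c).

Assume (c). Since $\cK_u$ is compact and convex, \eqref{sep} holds for some $w$. Then $u_t+w\cdot\nabla u=u_t(1-m\cdot w)\le0$, which is (d).

Finally, assume (d). Then $w\cdot\nabla\tau\ge1$, so \eqref{down} and \eqref{up} hold with $L=|w|$. Moreover, $w\cdot\nabla\zeta\le-\zeta_t\le-C^{-1}$ and $|\nabla\zeta|\le C$. Hence each level set of $u(t,\cdot)$ is a Lipschitz graph over the hyperplane $w^\perp$. In particular, this applies to $\partial\Omega_{1/2}(t)=\{\tau=t\}$, and (a) follows.

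It remains to find the speeds. By \eqref{blow} and the minimax theorem,
\[
\frac1r\max_{\bar B_r}\tau\to\min_{p\in\cK_u}|p|\qquad\text{and}\qquad\frac1r\min_{\bar B_r}\tau\to-\max_{p\in\cK_u}|p|
\]
as $r\to\infty$. Both limits are non-zero by (c). The distance from $0$ to $\{\tau=t\}$ is the least $r$ for which the maximum (if $t>\tau(0)$) or the minimum (if $t<\tau(0)$) of $\tau$ on $\bar B_r$ equals $t$. This yields the limits $c_\pm$, and \eqref{speeds} follows from part (i).

\section{Proof of Theorem \ref{T:main}(iii)}\label{s:iii}

\subsection{Proof of the equivalence}
If $\Psi_0(t)$ is a limit of translates of $u$, then $\tau$ is almost constant on arbitrarily large balls, and \eqref{down} fails for every $L$.

Conversely, suppose that \eqref{down} fails for every $L$. Then there are $x_n$ with $\tau>\tau(x_n)-1$ on $B_n(x_n)$. A subsequence of $u(\tau(x_n)+\cdot,x_n+\cdot)$ converges to some $\tilde u\in\cE$ whose arrival time is at least $-1$ everywhere. By \eqref{blow}, we have $p\cdot x\ge0$ for all $p\in\cK_{\tilde u}$ and all $x$. So $\cK_{\tilde u}=\{0\}$ and $\tilde u=\Psi_0(t)$.

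If $0$ is an extreme point of $\cK_u$, then part (i) now shows that $u$ does not have bounded width. Case (a) is contained in part (ii).

\subsection{Proof of bounded width in cases (b) and (c)}
The next lemma says that a solution which is nearly constant in space on a large ball must decay at nearly the slowest possible rate throughout its past.

\begin{lem}\label{L:flat}
Suppose that $t_n=\tau(x_n)$ and $u(t_n+\cdot,x_n+\cdot)\to\Psi_0(t)$. For each $\ep>0$ there is $C_\ep$ such that for all large $n$,
\[
\ln u(t_n-s,x_n)\ge-(1+\ep)s-C_\ep\qquad\text{for all }s\ge0.
\]
\end{lem}

\begin{proof}
We may assume that $\ep<\frac1{10}$, and it suffices to prove the claim with $1+C\ep$ in place of $1+\ep$. Translate $u$ so that $(t_n,x_n)=(0,0)$. Since $|\nabla\tau|\le\frac12$ by part (i), \eqref{zetatau} shows that $u\le e^{t/C}$ in the cone $D:=\{|x|\le-t\}$. Let
\[
\alpha:=\frac{\nabla u}u,\qquad \rho:=\frac{u_t}u,\qquad\hat\cG:=-\partial_t+\Delta+2\alpha\cdot\nabla .
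\]
The functions $\alpha$ and $\rho$ are bounded, and
\[
\hat\cG\ln u=|\alpha|^2-\frac{f(u)}u,\qquad\hat\cG\rho=\Big(\frac{f(u)}u-f'(u)\Big)\rho .
\]
Hence $|\hat\cG\rho|\le Cu^\gamma\le C_1\eta e^{\eta t}$ in $D$, for some $C_1,\eta>0$ depending only on $f$ and $d$.

Take $L=L(\ep)$ so large that $C_1e^{-\eta L}\le\ep^3$, and that in $D\cap\{t\le-L\}$ we have
\[
\rho\ge1-\ep^3+|\alpha|^2\qquad\text{and}\qquad \frac{f(u)}u\le1+\ep .
\]
This is possible by \eqref{LY}. We also require that $\Psi_0'(-L)/\Psi_0(-L)<1+\ep^3$. Then $\rho(-L,0)\le1+\ep^3$ for large $n$.

Let $\hat P_s=(-L-s,\hat X_s)$ be the process with generator $\hat\cG$ and $\hat X_0=0$, stopped when it leaves $D$. Up to that time,
\[
A_s:=\rho(\hat P_s)-1+\ep^3+C_1e^{-\eta(L+s)}\ge|\alpha(\hat P_s)|^2
\]
is a non-negative supermartingale with $A_0\le3\ep^3$. By the maximal inequality, $|\alpha(\hat P_s)|\le\ep$ for all $s$ with probability at least $1-3\ep$. The martingale parts of $\hat X_s$ and $\ln u(\hat P_s)$ have quadratic variation at most $Cs$. So if $L$ is large enough, then with probability at least $\frac12$ both have norm at most $\ep(L+s)$ for all $s$.

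Take a path for which both events occur. It satisfies $|\hat X_s|\le3\ep(L+s)$, so it never leaves $D$, and
\[
\ln u(\hat P_s)\ge\ln u(-L,0)-(1+\ep)s-\ep(L+s)\qquad\text{for all }s\ge0.
\]
We have $|\nabla\ln u|\le C$, and $\ln u(-L,0)\ge-C(1+L)$ by \eqref{zetatau}. Therefore $\ln u(-L-s,0)\ge-(1+C\ep)s-C_\ep$ for all $s\ge0$. Since $u$ increases in time, the lemma follows.
\end{proof}

Suppose that $u$ does not have bounded width, and let $(t_n,x_n)$ be as in Lemma \ref{L:flat}. The lemma and $|\nabla\ln u|\le C$ give $\limsup_{t\to-\infty}t^{-1}\ln u(t,0)\le1$. By \eqref{LY}, the corresponding lower limit is at least $1$. So (c) does not hold.

Assume that (b) holds, and let $V$ be the linear span of $\cK_u$. Since $\nabla u\in V$ everywhere, we may take $x_n\in V$. By \eqref{blow}, there are $\eta,C'>0$ such that
\begin{equation}\label{coercive}
\tau(x)\le-\eta|x|+C'\qquad\text{for all }x\in V.
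\end{equation}
Apply Lemma \ref{L:flat} with $s:=|x_n|/\sqrt\ep$, and then \eqref{harnack} along the segment from $(t_n-s,x_n)$ to $(t_n,0)$, which has speed $\sqrt\ep$. For small $\ep$ and large $n$, this gives
\[
\ln u(t_n,0)\ge-3\sqrt\ep\,|x_n|-C_\ep'.
\]
By \eqref{zetatau}, we get $\tau(0)\le\tau(x_n)+C\sqrt\ep\,|x_n|+C_\ep''$. If $C\sqrt\ep<\eta$, then \eqref{coercive} shows that the sequence $x_n$ is bounded. But then $\Psi_0(t)$ is a translate of $u$, so $\cK_u=\{0\}$. This contradicts (b), and the proof is complete.

\section{Proof of Theorem \ref{T:kpp}}\label{s:kpp}

Write $u=u_\mu$ and $v=v_\mu$. We have $1\le v_t/v\le2$, and $\Delta v\le(\Delta v)_t\le2\Delta v$.

By Theorem \ref{T:old}(i), for any sequence of points $Q_n$ we have $u(Q_n)\to0$ if and only if $v(Q_n)\to0$. Also, $u(Q_n)\to1$ if $v(Q_n)\to\infty$. The converse of the last statement holds as well. Indeed, if $u(Q_n)\to1$, then $u(Q_n-(T,0))\to1$ for each $T>0$ by the Harnack inequality for $1-u$. Hence $\liminf_nv(Q_n)\ge e^T$ for each $T$.

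Consequently, bounded width and doubly bounded width can be expressed in terms of $v$ alone. For instance, $u$ has bounded width if and only if for each $M>1$ there is $L$ such that
\begin{equation}\label{vwidth}
v(t,x)\ge\frac1M\quad\Longrightarrow\quad\max_{\bar B_L(x)}v(t,\cdot)\ge M .
\end{equation}
So in deciding these two properties we may assume that $f(u)=u(1-u)$, and then Theorem \ref{T:main} applies. In that case $v(\tau(x),x)$ is bounded above and away from $0$. Since
\[
\frac1r\ln v(rt,rx)\to\max_{\xi\in\supp\mu}\big((1+|\xi|^2)t-\xi\cdot x\big)\qquad\text{as }r\to\infty,
\]
we obtain from \eqref{blow} that
\[
\cK_u=\ch\Big\{\frac\xi{1+|\xi|^2}:\xi\in\supp\mu\Big\}.
\]
Multiplying the points of a compact set by positive numbers does not affect whether its convex hull contains $0$, has $0$ as an extreme point, or has $0$ in its relative interior. So $\cK_u$ and $K$ agree in these three respects.

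\smallskip
(i) If $u$ is a transition front, then it has doubly bounded width, and Theorem \ref{T:main}(ii) gives $0\notin K$. Conversely, if $0\notin K$, then $\xi\cdot e\ge\alpha>0$ on $\supp\mu$ for some $\alpha$ and some unit vector $e$. So the hypothesis of Theorem \ref{T:old}(ii) holds, and $u$ is a transition front.

\smallskip
(ii) Suppose that $\Delta v\ge\eta>0$ on $\{v=1\}$. If $v(t,x)\in[\frac1M,M]$, then $v(t',x)=1$ for some $t'$ with $|t-t'|\le\ln M$. Hence $\Delta v(t,x)\ge\eta M^{-2}$. The average of $e^{-\xi\cdot y}$ over $|y|=L$ is at least $L^2|\xi|^2/(2d)$. So the average of $v(t,\cdot)$ over $\partial B_L(x)$ is at least $L^2\eta M^{-2}/(2d)$, and \eqref{vwidth} holds for large $L$.

Conversely, suppose that $v(t_n,x_n)=1$ and $\Delta v(t_n,x_n)\to0$. Then the probability measures $e^{-\xi\cdot x_n+(1+|\xi|^2)t_n}d\mu(\xi)$ have second moments tending to $0$. Hence $v(t_n,x_n+\cdot)\to1$ locally uniformly, and \eqref{vwidth} fails for $M=2$. This proves the criterion \eqref{crit}. The other claims in (ii) follow from Theorems \ref{T:old}(i) and \ref{T:main}(iii).

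\smallskip
(iii) Let $\varphi(s):=-sx_2+(1+s^2)t$ and $I_b:=\int_0^{1/2}s^be^{\varphi(s)}ds$. For $\mu=\mu_b$ we have
\[
v=I_0+J,\qquad J:=2e^{t/4}\cosh(x_1/2)\,I_b,\qquad I_2+\tfrac14J\le\Delta v\le I_2+\tfrac12J .
\]
Let $b>\frac14$, and take $x=(0,e^t)$ with $t\to\infty$. Then $I_{b'}\sim\Gamma(1+b')e^{-b't}$ for each $b'\ge0$. So $v\to1$ and $\Delta v\to0$. After changing $t$ by $o(1)$ we have $v=1$, so \eqref{crit} fails.

Now let $b\le\frac14$, and suppose that $v=1$ and $\Delta v\to0$ along a sequence of points. Then $J\to0$, $I_2\to0$, and $I_0\to1$. We have
\[
\varphi(\tfrac12-s)-\varphi(s)=(\tfrac12-2s)(\tfrac t2-x_2),
\]
so $x_2\le\frac t2$ would imply $I_2\ge I_0/32$. Hence eventually $x_2>\frac t2$. If $t<0$, this gives $\varphi<0$ on $[0,\frac12]$ and $I_0<\frac12$. So eventually $t\ge0$, and then $\varphi\le t$ on $[0,\frac12]$. The interval $[0,\frac12e^{-t}]$ thus contributes at most $\frac12$ to $I_0$, and
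\[
J\ge2e^{t/4}\big(\tfrac12e^{-t}\big)^b\big(I_0-\tfrac12\big)\ge I_0-\tfrac12 .
\]
This contradicts $J\to0$, so \eqref{crit} holds.

\section{Appendix}

Here we prove Lemma \ref{L:apriori}.

\smallskip
\emph{Step 1: $|\nabla u|\le Cu$.} Fix $t_0\in\RR$ and $\ep\in(0,1)$. As in \cite{GWZ}, we first consider the solution $\bar u$ on $[t_0,\infty)\times\RR^d$ with initial datum $\ep+(1-\ep)u(t_0,\cdot)$. It satisfies $\ep\le\bar u\le1$ and has a bounded gradient. Let
\[
\eta(y):=3y-y^{1+\gamma},\qquad q:=-\int_{\bar u}^1\frac{dy}{\eta(y)}\le0,\qquad R:=|\nabla q|^2,
\]
and $\cL:=\partial_t-\Delta-2\eta'(\bar u)\nabla q\cdot\nabla$. With $f$ and $\eta$ evaluated at $\bar u$, we have $q_t=\Delta q+\eta'R+f/\eta$. Therefore
\[
\cL q=\frac f\eta-\eta'R,\qquad\cL R\le2\eta\eta''R^2+2\Big(f'-\frac{f\eta'}\eta\Big)R .
\]
Here $\eta'\ge1$, $f/\eta\le C$, $\eta\eta''\le-2\gamma\bar u^\gamma$, and $|f'-f\eta'/\eta|\le C\bar u^\gamma$. So there is $R_0=R_0(f)$ such that $\cL q\le R_0-R$ everywhere, and $\cL R\le0$ wherever $R\ge R_0$.

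The function $Z:=(t-t_0)(R-R_0)+q$ is non-positive at time $t_0$, and $\cL Z\le0$ wherever $Z>0$. On bounded time intervals, $Z$ and the coefficients of $\cL$ are bounded. Hence $Z\le0$ by the maximum principle, that is, $R\le R_0-q/(t-t_0)$. Letting $\ep\to0$ and then $t_0\to-\infty$ gives $|\nabla u|\le\sqrt{R_0}\,\eta(u)\le Cu$.

\smallskip
\emph{Step 2: proof of (ii) and (iii).} Step 1 gives $e^{-C|y|}\le u(t,x+y)/u(t,x)\le e^{C|y|}$. The lower bound, \eqref{AW}, and the comparison principle yield (iii). Since $0\le f(u)\le Cu$, comparison with linear equations also shows that
\[
|\ln u(P)-\ln u(P')|\le C(1+|P-P'|)\qquad\text{for all }P,P'\in\RR\times\RR^d.
\]
Apply Schauder estimates to $u_n/u_n(0,0)$, and then to its first derivatives. This proves (iv) for all sequences such that $u_n(0,0)$ stays away from $1$.

If $\tilde u$ is a normalized limit with $u_n(0,0)\to0$, then $e^{-t}\tilde u$ is a positive ancient solution of the heat equation. The Li--Yau inequality \cite{LY} gives $\tilde u_t/\tilde u\ge1+|\nabla\tilde u|^2/\tilde u^2$, and \eqref{LY} follows by compactness. By \eqref{LY}, the derivative of $\sigma\mapsto\ln u(t+\sigma,x+\sigma w)$ is at least $1-\ep-\frac14|w|^2\ge0$ whenever $u(t+\sigma,x+\sigma w)\le\delta_\ep$. This proves \eqref{harnack}.

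\smallskip
\emph{Step 3: $|\nabla u|\le u_t$.} Fix $|w|\le1$ and let $u^\sigma(t,x):=u(t+\sigma,x+\sigma w)$ for $\sigma>0$. Choose $\delta\in(0,\delta_{1/4}]$ such that $f'\le-\kappa/2$ on $[1-\delta,1]$, and let
\[
D_\sigma:=\{u>\delta\}\cap\{u^\sigma<1-\delta\}.
\]
We claim that if $u^\sigma\ge u$ on $D_\sigma$, then $u^\sigma\ge u$ everywhere. By \eqref{harnack}, we have $u^\sigma\ge u$ wherever $u\le\delta$. So at any point where $u>u^\sigma$, both values lie in $[1-\delta,1]$. Hence $z:=(u-u^\sigma)_+$ is a bounded ancient subsolution of $z_t=\Delta z-\frac\kappa2z$. It therefore vanishes, which proves the claim.

By (iii), $D_\sigma$ is empty for all large $\sigma$. So
\[
\sigma^*:=\inf\{\sigma>0:u^{\sigma'}\ge u\text{ for all }\sigma'\ge\sigma\}
\]
is finite. Suppose that $\sigma^*>0$. By the claim, there are $\sigma_n\uparrow\sigma^*$ and $P_n\in D_{\sigma_n}$ with $u^{\sigma_n}(P_n)<u(P_n)$. Since $u$ is Lipschitz,
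\[
\delta<u(P_n)\le u^{\sigma^*}(P_n)\le\min\{u(P_n),1-\delta\}+o(1).
\]
So a subsequence of $u(P_n+\cdot)$ converges to some $\tilde u\in\cE$ with $\tilde u^{\sigma^*}\ge\tilde u$, and equality holds at the origin. By the strong maximum principle, equality holds for all $t\le0$. Then $\tilde u(-j\sigma^*,-j\sigma^*w)=\tilde u(0,0)$ for all integers $j\ge1$, which contradicts (iii) because $|w|<c^*$. Thus $\sigma^*=0$, and $u_t+w\cdot\nabla u\ge0$ for all $|w|\le1$.

\smallskip
\emph{Step 4: proof of (i) and (iv).} The function $z:=1-u$ is a positive solution of a linear equation with bounded coefficients. So the Harnack inequality gives $z(t-1,x)\le Cz(t,x)$. By Step 3, $z$ is non-increasing in time and $z(t,y)\le z(t-|x-y|,x)$. Hence
\[
|\ln z(P)-\ln z(P')|\le C(1+|P-P'|),
\]
and Schauder estimates complete the proof of (iv). They also give $u_t+|\nabla u_t|\le Cu(1-u)$.

It remains to show that $u_t\ge C^{-1}u(1-u)$. If this fails, then some normalized limit has $\tilde u_t(0,0)=0$. By Step 3, $\tilde u_t$ does not change sign and $|\nabla\tilde u|\le|\tilde u_t|$. Since $\tilde u_t$ solves a linear parabolic equation, it vanishes for $t\le0$. So $\tilde u$ is constant for $t\le0$, which is impossible in each of the three cases in (iv). \qed

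\end{document}
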